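\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{para}[thm]{\bf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
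\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\kl}{\mathfrak{l}}
\newcommand{\kq}{\mathfrak{q}}

\begin{document}

\title[Ordinary forms of partial weight one]{On ordinary Hilbert modular forms of partial weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realize Hilbert modular forms of partial weight one as the locally algebraic vectors of an admissible Banach representation of $\SL_2(\Q_p)$ of rank zero, and use it to control the Galois conjugates of a Hida family. As an application, let one weight and the level at a prime $v$ of degree one vary freely. We prove that, over any totally real field, there are only finitely many twist classes of $v$-ordinary non-CM eigenforms of partial weight one that are square-integrable at a second place.
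\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A $p$-adic eigenform of weight one is rarely classical. Pan \cite{Pan22} explained this by means of completed cohomology: an overconvergent eigenform of weight one with irreducible Galois representation has the eigenvalues of a classical form exactly when its Sen operator vanishes. One would like to know how often classicality in irregular weight can occur along a $p$-adic family. For elliptic modular forms, Ghate and Vatsal \cite{GV04} showed that a Hida family with infinitely many classical points of weight one has complex multiplication (CM). Their proof rests on the finiteness of the image of Galois.

Over a totally real field $F$ there are also forms of \emph{partial weight one}: some of the weights $k_\tau$, $\tau:F\to\R$, equal $1$ and the others do not. Their Galois images are infinite, and the remaining weights can tend to infinity. The first examples without CM were found by Moy and Specter \cite{MS15}. It is natural to expect that such examples are sporadic and never move in families. The analogous expectation for Bianchi modular forms goes back to Calegari and Mazur \cite{CM09}.

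To state our result, fix an embedding $\tau_0:F\to\Qb\subset\bC$, a finite place $v$ of $F$ with $F_v=\Q_p$, and an embedding $\iota:\Qb\to\Qb_p$ such that $\iota\circ\tau_0$ induces $v$. By an \emph{eigenform} we mean a cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$, with central character of finite order, generated by a holomorphic form whose weights $k_\tau\geq1$ are all odd. It has CM if $\pi\cong\pi\otimes\eta$ for some $\eta\neq1$. Suppose $k=k_{\tau_0}\geq3$. We call $\pi$ \emph{ordinary at $v$} if $\pi_v$ is the normalized induction of two characters $\chi_1,\chi_2$ such that $\iota(\chi_1(p)/\chi_2(p))$ has valuation $\pm(k-1)$. Nothing is required at the other places above $p$.

\begin{thm}[see \ref{endproof}]\label{main}
Fix an ideal $\mathfrak n$ of $F$ and odd integers $k_\tau\geq1$ for $\tau\neq\tau_0$, at least one of which equals $1$. Up to twist, there are only finitely many eigenforms $\pi$ without CM such that
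\begin{enumerate}
\item $\pi$ has weight $k_\tau$ at each $\tau\neq\tau_0$, and some weight $k\geq3$ at $\tau_0$;
\item the conductor of $\pi$ divides $\mathfrak n v^n$ for some $n$;
\item $\pi$ is ordinary at $v$;
\item $\pi$ is square-integrable at some place other than $\tau_0$.
\end{enumerate}
\end{thm}

Both $k$ and $n$ are unbounded here. In particular, when $k$ is large, every eigenform satisfying (1)--(4) has CM, whatever its level at $v$. Condition (4) is automatic if one of the fixed weights is at least $3$. There is no hypothesis on $p$ or on residual representations, and the proof uses neither Galois representations nor the Ramanujan conjecture.

\begin{rem}
This is less than one would like to know. One expects finiteness in the weight aspect without (3) and (4), and we do not prove this. We also do not prove the conjecture of Calegari--Mazur; see Remark \ref{limits}.
\end{rem}

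\begin{rem}
The closest earlier work is that of Stubley \cite{Stu23}. He reproved the theorem of Ghate--Vatsal by a method designed for partial weight one, and indicated how it might be carried over. Two ideas used below come from there and from Hida \cite{Hid11}. The first is that small Hecke fields force the Hecke eigenvalues of a family to be built from exponential functions. The second is that this shape can be transported from one weight to another.

In \cite{Stu23} the Hecke fields are bounded because conjugates of an ordinary form of weight one are again ordinary. In our situation $v$ corresponds to the large weight, so conjugates need not be ordinary. We therefore need a different bound. Our way of producing the CM field is also different.
\end{rem}

We now explain the proof. As in \cite{Pan22}, the idea is to find forms of irregular weight inside an admissible representation of a $p$-adic group, although we do not use the theorems of that paper. Condition (4) lets us pass to a quaternion algebra that is definite at $\tau_0$. The tower of levels at $v$ is then \'etale over an integral model, and we can complete coherent $H^0$ along it.

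\begin{thm}[Proposition \ref{Banach}]
There is an admissible unitary Banach representation $\Pi$ of $\SL_2(\Q_p)$ whose locally algebraic vectors are given by the quaternionic forms of weights $(k,(k_\tau))$, $k\geq2$. Its dual is a torsion module over the Iwasawa algebra.
\end{thm}

The torsion property is used twice. First, it bounds the number of eigenforms of level $v^n$ by $O(p^n)$, as in the work of Calegari--Emerton \cite{CE09}. Hence the Hecke fields along a Hida family have bounded degree over $\Q(\mu_{p^\infty})$. The eigenvalue at a prime $\kl$ is then an algebraic function of finitely many exponentials $k\mapsto\alpha^k$, with $\alpha$ algebraic.

Second, conjugate the family by $\sigma\in\Gal(\Qb/F)$. Varying the weight and the nebentypus separately gives a two-parameter array of classical forms, and a torsion module has no room for two independent parameters. This forces the ratio $\log_p\sigma(\alpha)/\log_p\alpha$ to be independent of $\alpha$ and $\kl$. By the six exponentials theorem the ratio is $\pm1$. The resulting quadratic character defines the CM field.

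The paper is organized as follows. In \S\ref{CCC} we construct $\Pi$. In \S\ref{RIG} we prove two rigidity statements that do not involve automorphic forms. In \S\ref{HF} we apply them to Hida families.

\subsection*{Notation}
We view $F\subset\Qb\subset\Qb_p$ through $\tau_0$ and $\iota$, and write $G_F=\Gal(\Qb/F)$ and $\mu=\mu_{p^\infty}$. The \emph{house} of an algebraic number is the largest complex absolute value of its conjugates. The letter $L$ denotes a finite extension of $\Q_p$, enlarged when necessary, with ring of integers $\cO$ and uniformizer $\varpi$.

For $n\geq3$ let $K_n\subset\SL_2(\Z_p)$ be the principal congruence subgroup of level $p^n$, and put $K=K_3$. Let $V_j$ be the $j$-th symmetric power of the standard representation of $\SL_2$. Let $I(\chi)$ be the normalized smooth principal series of $\SL_2(\Q_p)$ attached to a character $\chi$ of $\Q_p^\times$.

\section{Completed coherent cohomology}\label{CCC}

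\subsection{Shimura varieties with a definite place}

\begin{para}
Fix weights $(k_\tau)_{\tau\neq\tau_0}$ as in Theorem \ref{main} and a place $w\neq\tau_0,v$ of $F$. If $w$ is real, assume $k_w\geq3$. Let $B$ be the quaternion algebra ramified exactly at $\tau_0$ and $w$, and let $G$ be its group of elements of norm one. Then $G(F_v)=\SL_2(\Q_p)$, and $G$ is split at $r\geq1$ real places.

We use the usual auxiliary datum of PEL type (\cite[\S6]{Del71}, \cite[\S2]{Car86}). Let $F'$ be the compositum of $F$ with an imaginary quadratic field in which $p$ splits, and let $D=B\otimes_FF'$. There is a unitary similitude group $G'/\Q$ attached to $D$ whose derived group is $\mathrm{Res}_{F/\Q}G$. Its signature is $(1,1)$ at the real places where $B$ splits, and it is definite at the others. Its Shimura varieties are projective. They carry an abelian scheme $A$ of dimension $4[F:\Q]$ with an action of an order of $D$ containing $\cO_{F'}$.

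Extend each $\tau$ to an embedding $\tilde\tau$ of $F'$, choosing $\tilde\tau_0$ so that the $\tilde\tau_0$-part of $\Lie A$ is zero. Let $\tilde v$ be the place above $v$ induced by $\tilde\tau_0$. The group $G'(\Q_p)$ has a direct factor $\GL_2(\Q_p)$, which governs level structures on $A[\tilde v^\infty]$.
\end{para}

\begin{para}
Let $U^v$ be a compact open subgroup of the complementary factor of $G'(\A_f)$. Assume it is contained in the principal congruence subgroups of two distinct odd prime levels different from $p$. Put $K^v=U^v\cap G(\A_{F,f}^v)$; this group can be made arbitrarily small. Let $\Sigma$ be a finite set of primes of $F$, containing those above $p$, outside which all the data are unramified.

Let $Z=1+p^3\Z_p$, viewed in the centre of $\GL_2(\Q_p)$. Let $S_n$ be the neutral component of the Shimura variety of level $U^v\times ZK_n$. Arithmetic subgroups of the abelianization of $G'$ are finite, so
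\[S_n(\bC)=\Gamma_n\backslash\mathbb H^r,\qquad \Gamma_n=G(F)\cap K^vK_n.\]
By strong approximation, $S_n\to S:=S_3$ is Galois with group $K/K_n$. The set of components of the Shimura variety does not depend on $n$. Hence the whole tower, with its action of $G(F_v)$ and its Hecke correspondences for $G$, is defined over one number field.

After enlarging this field, the $\tilde\tau$-part of $H^1_{\dR}(A/S)$ is the sum of two copies of a vector bundle $\cH_\tau$ of rank two. If $B$ splits at $\tau$, the Hodge filtration is a line bundle $\omega_\tau\subset\cH_\tau$. Let $\cV$ be the tensor product of the $\omega_\tau^{k_\tau}$ and, when $w$ is real, of $\Sym^{k_w-2}\cH_w$. It is a subbundle of $H^1_{\dR}(A/S)^{\otimes h}$ for some $h$. For $j\geq0$ put
\[\cA_j=\varinjlim_n H^0(S_n,\cV\otimes\Sym^j\cH_{\tau_0}).\]
Over $\bC$ this is the space of holomorphic automorphic forms on $G$ of tame level $K^v$, of weight $j+2$ at $\tau_0$ and of weight $k_\tau$ elsewhere.

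For $\kl\notin\Sigma$, let $T_\kl$ be the double coset operator of $\mathrm{diag}(\varpi_\kl,\varpi_\kl^{-1})$ and put $t_\kl=(T_\kl+1)/N\kl$. On a representation with Satake parameters $a,b$, the eigenvalue of $t_\kl$ is $a/b+1+b/a$.
\end{para}

\begin{lem}\label{model}
Let $\kq$ be a finite place of $\Qb$. Over the ring of integers of a sufficiently large local field in $\Qb_\kq$, the variety $S_n$ has a normal flat projective model over which $A$ extends to an abelian scheme.
\end{lem}

\begin{proof}
We first check that $A_x$ has potentially good reduction for every $x\in S_n(\Qb_\kq)$. Consider the character group of the toric part of its semistable reduction. Tensored with $\Q$, this is a $D$-module of dimension at most $4[F:\Q]$. A non-zero $D$-module has dimension at least $4[F:\Q]$. So if the reduction is not good, it is purely toric. Then $\Lie A_x$ is free over $F'\otimes\Qb_\kq$, which contradicts the signature at $\tau_0$.

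The abelian scheme $A$ has a polarization and a full level structure of level prime to $\kq$. So $S_n$ maps to a quasi-projective fine moduli scheme $\mathscr M$ of abelian varieties over the ring of integers. Take the closure of the graph in the product of a projective model of $S_n$ with a compactification of $\mathscr M$. Every closed point of its special fibre is the specialization of some $x$, so the closure maps to $\mathscr M$. Its normalization is the required model.
\end{proof}

\begin{para}\label{norms}
Integral de Rham cohomology defines a norm on $H^1_{\dR}(A_x)$ for each $x\in S_n(\Qb_\kq)$, and hence on the fibres of all our bundles. By Lemma \ref{model}, global sections have finite supremum norm.

An element $g\in G(\A_{F,f})$ acts on sections by $(gf)(x)=\varphi_g^*f(xg)$, where $\varphi_g:A_x\to A_{xg}$ is a $D$-linear quasi-isogeny. Suppose $g\in G(F_\kl)$ for some prime $\kl$. Then there is a power $\mathfrak a$ of $\kl$ such that $a\varphi_g$ is a homomorphism for every $a\in\mathfrak a$. Therefore
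\begin{equation}\label{est}
\|\varphi_g^*\|\leq|\tau(\mathfrak a)|_\kq^{-1}\quad\text{on }\cH_\tau.
\end{equation}
For the elements $g$ occurring in $T_\kl$ we can take $\mathfrak a=\kl$. So every eigenvalue $t$ of $t_\kl$ on $\cA_j$ satisfies
\begin{equation}\label{eigbound}
|t|_\kq\leq|\kl|_\kq^{-j}\,|N\kl|_\kq^{-h-1}.
\end{equation}
\end{para}

\subsection{A Banach representation of rank zero}

\begin{prop}\label{Banach}
There is an admissible unitary $L$-Banach representation $\Pi$ of $\SL_2(\Q_p)$, with commuting continuous equivariant endomorphisms $t_\kl$ for $\kl\notin\Sigma$, such that:
\begin{enumerate}
\item its space of locally algebraic vectors is $\bigoplus_{j\geq0}V_j\otimes\cA_{j,L}$, compatibly with $\SL_2(\Q_p)$ and the $t_\kl$;
\item the dual of its unit ball is a torsion $\cO[[K]]$-module;
\item for each $j$ we have $\dim\Hom_{K_n}(V_j,\Pi)=O(p^{2n})$.
\end{enumerate}
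\end{prop}

\begin{proof}
Let $\cS/\cO$ be a model of $S$ as in Lemma \ref{model}, for the place $\iota$. We may assume it has an $\cO$-point. The endomorphisms of $A$ extend to $\cS$ by normality. The $p$-divisible group $A[\tilde v^\infty]$ has dimension zero, because $\tilde\tau_0$ is the only embedding inducing $\tilde v$. So it is \'etale, and the tower $(S_n)$ extends to a tower $(\cS_n)$ of finite \'etale Galois covers of $\cS$.

Put $\cE=H^1_{\dR}(A/\cS)^{\otimes h}$ and
\[\widetilde\Pi^\circ=\varprojlim_m\varinjlim_nH^0(\cS_n,\cE/\varpi^m),\qquad\widetilde\Pi=\widetilde\Pi^\circ[1/p].\]
The $K$-invariants of $\widetilde\Pi^\circ/\varpi$ embed in the finite group $H^0(\cS,\cE/\varpi)$. Hence $\widetilde\Pi$ is an admissible Banach representation of $K$. Its elements can be evaluated at the points of $\varprojlim_nS_n(\Qb_p)$. Since the $\cS_n$ are normal, $\widetilde\Pi^\circ$ is the unit ball for the supremum norm.

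On the formal completion of $\cS$, the $\tilde v$-part of $H^1_{\dR}$ is canonically $\Hom(T_{\tilde v}A,\cO_\cS)$, since $A[\tilde v^\infty]$ is \'etale. The monodromy of $T_{\tilde v}A$ lies in $Z\times K$. Its $Z$-component is geometrically trivial, so it is an unramified character of $\Gal(\Qb_p/L)$. After division by a period of this character, the level structure trivializes $\cH_{\tau_0}$ on the completed tower.

By \'etale descent modulo $\varpi^m$ and the theorem on formal functions, we obtain
\[\Hom_{K_n}(V_j,\widetilde\Pi)=H^0(S_{n,L},\cE\otimes\Sym^j\cH_{\tau_0}).\]
So the locally algebraic vectors of $\widetilde\Pi$ whose values lie in $\cV$ form the space $\bigoplus_jV_j\otimes\cA_{j,L}$. Let $\Pi$ be the closure of this space. Taking values in $\cV$ is a closed condition, so $\Pi$ has no further locally algebraic vectors.

The trivialization comes from the level structure. Hence $G(F_v)$ and the $T_\kl$ act on these vectors by the formula in \ref{norms}, applied to $\cV$ alone. Only embeddings $\tau\neq\tau_0$ occur in $\cV$, and none of them induces $v$. By \eqref{est} these operators have norm at most one, so they extend to $\Pi$. This proves (1).

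By a theorem of Harris (see \cite[Theorem 2.1]{BLLS}), an admissible Banach representation $\Pi'$ of $K$ whose dual has rank $\rho$ satisfies
\[\dim(\Pi')^{K_n}=\rho\,[K:K_n]+O(p^{2n}).\]
Now $\dim\Pi^{K_n}=\dim\cA_0^{K_n}$ is the multiplicity in $L^2(\Gamma_n\backslash G(F\otimes\R))$ of a fixed irreducible representation. This representation is not square-integrable, because one of the weights is $1$. The cocompact lattices $\Gamma_n$ are normal in $\Gamma_3$ and have trivial intersection. By the limit multiplicity theorem of DeGeorge--Wallach \cite{DW78}, the multiplicity is $o([K:K_n])$. This proves (2).

The dual of $V_j\otimes\Pi$ also has rank zero, as one sees modulo $\varpi$. So Harris's theorem gives (3).
\end{proof}

\subsection{Galois conjugates}

\begin{para}\label{facts}
We will use the following standard facts.
\begin{enumerate}
\item[(a)] (\cite{Shi78}, \cite{BHR94}) For an eigenform $\pi$ and $\sigma\in\mathrm{Aut}(\bC)$, there is an eigenform $\sigma\pi$ of weight $k_{\sigma^{-1}\tau}$ at $\tau$. At every finite place, its restriction to $\SL_2$ is the $\sigma$-conjugate of that of $\pi$.
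\item[(b)] (\cite{LL79}) Every automorphic representation of $G$ occurs in the restriction of one of $B^\times$. If an automorphic representation of $B^\times$ has no non-trivial self-twist, every constituent of its restriction to $G$ is automorphic.
\item[(c)] (\cite[Theorem 4.1.2]{Ram00}) If $t_\kl(\pi)=t_\kl(\pi')$ for almost all $\kl$, then $\pi'$ is a twist of $\pi$.
\end{enumerate}

Let $\cP$ be the set of eigenforms without CM such that
\begin{itemize}
\item the weight at $\tau_0$ is at least $3$, and the other weights are a permutation of $(k_\tau)_{\tau\neq\tau_0}$;
\item the finite part transfers to $B^\times(\A_{F,f})$, and the transfer has a non-zero $K^v$-fixed vector.
\end{itemize}
By (a), the set $\cP$ is stable under $G_F$. By (b) and the Jacquet--Langlands correspondence, every eigensystem in $\cA_j$ with $j$ odd comes from an eigenform that either lies in $\cP$ or has CM.

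Repeat the construction of $\Pi$ for each permutation of the weights, with tame level contained in $K^v$. If $w$ is real, move it along with the weights; this does not change $G(\A_{F,f})$. Let $\Pi^{\mathrm{tot}}$ be the direct sum of these finitely many representations, and enlarge $\Sigma$ accordingly. It satisfies (2) and (3) of Proposition \ref{Banach}.
\end{para}

\begin{lem}\label{Pprops}
Let $\pi\in\cP$ have weight $j+2$ at $\tau_0$.
\begin{enumerate}
\item The eigenspace of $\Pi^{\mathrm{tot}}\otimes_L\Qb_p$ for $(t_\kl(\pi))_\kl$ contains $V_j\otimes\pi_v'$, for some irreducible constituent $\pi'_v$ of $\pi_v|_{\SL_2}$. In particular it is infinite-dimensional.
\item The number $t_\kl(\pi)$ is algebraic and totally real, and its denominator is bounded in terms of $\kl$ and $j$. If $\kq$ is a finite or infinite place of $\Qb$ not above $\kl$, then $|t_\kl(\pi)|_\kq$ is bounded in terms of $\kl$ alone.
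\item Suppose $\pi_v|_{\SL_2}=I(\chi)$ with $\chi$ of sufficiently large conductor. Then the $t_\kl(\pi)$ generate an extension of $F(\mu)$ whose degree is bounded in terms of $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from (b). For (2), use \eqref{eigbound} at the finite places. At the infinite places, each $\sigma\pi$ is unitary, so $t_\kl(\sigma\pi)$ is real of absolute value at most $N\kl+2$.

For (3), let $p^n$ be the conductor of $\chi$, and let $F_\pi$ be the field generated over $F$ by the $t_\kl(\pi)$. The forms $\sigma\pi$, $\sigma\in G_F$, give $[F_\pi:F]$ distinct eigensystems. Each has local component $I(\sigma\chi)$, which is irreducible and has $p^{n-1}(p+1)$ independent $K_n$-fixed vectors. By (1) and Proposition \ref{Banach}(3), we get $[F_\pi:F]=O(p^n)$.

The root of unity $\zeta=\chi(1+p^3)$ has order $p^{n-3}$. If $\sigma$ fixes $F_\pi$, then (c) gives $\sigma\chi=\chi^{\pm1}$. Hence $\zeta+\zeta^{-1}\in F_\pi$, and $[F_\pi(\zeta):F(\zeta)]$ is bounded.
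\end{proof}

\section{Two rigidity statements}\label{RIG}

\subsection{Values at roots of unity}

\begin{para}
Let $\Lambda=\Z_p[[X-1]]\otimes_{\Z_p}\Qb_p$, a principal ideal domain, and let $\Omega$ be an algebraic closure of its fraction field. Choose compatible $p$-power roots of $X$ in $\Omega$. This defines $X^s$ for all $s\in\Q_p$. These elements are linearly independent over $\Qb_p$, being eigenvectors of $X\frac{d}{dX}$ with distinct eigenvalues. Put
\[\cR=\Qb[X^s:s\in\Q_p].\]
If $\I\subset\Omega$ is a finite $\Lambda$-algebra, a \emph{point} of $\I$ is a $\Qb_p$-algebra homomorphism $x:\I\to\Qb_p$. We write $t(x)$ for the image of $t\in\I$.
\end{para}

The next result is a variant of the rigidity principles in \cite{Hid11} and \cite[\S4]{Stu23}.

\begin{prop}\label{rigid}
Let $t\in\I$ and let $F_1$ be a number field. Suppose there are infinitely many points $x$ with $X(x)\in\mu$ for which $t(x)$ is algebraic, of bounded house and denominator, and of degree at most $e$ over $F_1(\mu)$. Then $t$ is a root of a monic polynomial over $\cR$ of degree at most $e$.
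\end{prop}

\begin{proof}
We begin with an easy case of Loxton's theorem \cite{Lox72}. Let $\zeta$ have order $p^n$, and write $a\in\Z[\zeta]$ as $\sum_{0\leq i<p^{n-1}}a_i\zeta^i$ with $a_i\in\Z[\mu_p]$. By orthogonality, the mean of $|\sigma a|^2$ over all conjugates is the sum over $i$ of the means of $|\sigma a_i|^2$. Each non-zero term of this sum is at least $1$. So if $a$ has bounded house, only boundedly many $a_i$ are non-zero, and they lie in a finite set.

Expand in a basis of $F_1(\mu)$ over $\Q(\mu)$. It follows that an element of $F_1(\mu)$ of bounded house and denominator is a linear combination of boundedly many elements of $\mu$, with coefficients in a fixed finite subset of $\Qb$.

Apply this to the coefficients of the minimal polynomials of the $t(x)$, and use the pigeonhole principle. We obtain a single polynomial $\Phi\in\Qb[X_1,\dots,X_d][Y]$, monic of degree at most $e$ in $Y$, with the following property. For infinitely many of our points $x$, there is $\xi\in\mu^d$ with $\Phi(\xi;t(x))=0$. Put
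\[H=\mathrm{Norm}_{\I/\Lambda}\,\Phi(X_1,\dots,X_d;t)\in\Lambda[X_1,\dots,X_d].\]
Then $H$ vanishes on a subset of $\mu^{d+1}$ on which the first coordinate takes infinitely many values.

We use the multiplicative Manin--Mumford theorem for formal tori (\cite{Mon81}, \cite{Ser18}). It says that the zeros in $\mu^{d+1}$ of a power series over $\cO$ are the torsion points of a finite union of torsion translates of formal subtori. Hence there are $\xi_i\in\mu$ and $b_i\in\Z_p$, with $b_0\neq0$, such that
\[H(\xi_0W^{b_0},\dots,\xi_dW^{b_d})=0\]
as a power series in $W-1$. Multiplying $W$ by a root of unity, we may assume $\xi_0=1$.

Substitute $W=X^{1/b_0}$. Then some conjugate of $t$ over the fraction field of $\Lambda$ is a root of $\Phi((\xi_iX^{b_i/b_0})_i;Y)\in\cR[Y]$. A $\Lambda$-automorphism of $\Omega$ multiplies each $X^s$ by a root of unity, so it preserves $\cR$. The conclusion therefore holds for $t$ itself.
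\end{proof}

\subsection{Torsion modules and two-parameter families}

\begin{para}\label{large}
Let $M$ be a finitely generated torsion $\cO[[K]]$-module without $\varpi$-torsion. Let $t_1,t_2$ be commuting endomorphisms of $M[1/p]$. Put $R=\cO[[T_1,T_2]][1/p]$ and $\partial_i=\partial/\partial T_i$. Given $f_1,f_2\in R[Y_1,Y_2]$, put
\[J=\partial_1f_1\,\partial_2f_2-\partial_2f_1\,\partial_1f_2.\]
We call a $\Qb_p$-point $z=(z_1,z_2)$ of the open unit bidisc \emph{large} if there is $y\in\Qb_p^2$ such that
\begin{itemize}
\item $f_1(z,y)=f_2(z,y)=0$ and $J(z,y)\neq0$;
\item $(M\otimes_\cO\Qb_p)/(t_1-y_1,t_2-y_2)$ is infinite-dimensional.
\end{itemize}
\end{para}

\begin{prop}\label{transv}
For all but finitely many $c\in p\Z_p$, there are only finitely many large points with $z_2=c$.
\end{prop}

\begin{proof}
We work with finitely generated modules over the Noetherian ring $\cO[[K]][[T_1,T_2]][1/p]$. The graded ring of $(\cO/\varpi)[[K]][[T_1,T_2]]$ is a polynomial ring in five variables. For a module $N$, let $d(N)$ be the Krull dimension of the graded module attached to the reduction of a lattice in $N$.

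The corresponding multiplicities do not depend on the lattice and are additive in exact sequences. So $d$ does not increase on passing to a quotient. Moreover, if $d(N)\leq m$ with $m\geq1$ and $\varphi$ is an injective endomorphism of $N$, then $d(N/\varphi N)\leq m-1$. Finally, if $d(N)\leq0$, then $N$ is finite-dimensional over $L$.

Let $N=M[[T_1,T_2]][1/p]$, with $Y_i$ acting as $t_i$. Since $M$ is torsion, $d(N)\leq4$. The derivations $\partial_i$ act on $N$ compatibly with their action on $R[Y_1,Y_2]$.

Suppose a derivation $\partial$ of $R[Y_1,Y_2]$ acts compatibly on one of our modules, and let $f\in R[Y_1,Y_2]$. The $f$-power torsion submodule is stable under $\partial$ and is killed by a power of $f$. Its annihilator is stable under $\partial$. Since we are in characteristic zero, so is the radical of the annihilator. Hence \emph{the $f$-power torsion is killed by a power of $\partial f$.}

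Applying this to $\partial_1$ and $\partial_2$, we see that $N[f_1^\infty]$ is killed by a power of $J$. The module
\[N_1=N/(N[f_1^\infty]+f_1N)\]
has $d(N_1)\leq3$. The derivation $\partial=(\partial_1f_1)\partial_2-(\partial_2f_1)\partial_1$ kills $f_1$, so it acts on $N_1$. It satisfies $\partial f_2=J$. Thus $N_1[f_2^\infty]$ is also killed by a power of $J$, and
\[N_2=N_1/(N_1[f_2^\infty]+f_2N_1)\]
has $d(N_2)\leq2$.

At a point $(z,y)$ where $f_1=f_2=0$ and $J\neq0$, the modules $N_2$ and $N$ have the same fibre. So the fibre of $N_2$ over $R$ at a large point is infinite-dimensional.

The kernels of the operators $T_2-c$ on $N_2$ form a direct sum. Since $N_2$ is Noetherian, all but finitely many of them vanish. For such $c$, the module $N_3=N_2/(T_2-c)N_2$ has $d(N_3)\leq1$. In the same way, all but finitely many monic irreducible polynomials in $L[T_1]$ act injectively on $N_3$, and their cokernels are finite-dimensional. This proves the proposition.
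\end{proof}

\section{Hida families}\label{HF}

\subsection{The ordinary part}

\begin{para}\label{ord}
Identify the diagonal torus of $\SL_2(\Q_p)$ with $\Q_p^\times$ through $a\mapsto\mathrm{diag}(a,a^{-1})$. Let $N_0$ be the group of upper unipotent matrices over $\Z_p$, and let $\overline P$ be the lower Borel subgroup. We use the following properties of Emerton's ordinary part (\cite[Theorems 3.4.8 and 4.4.6]{Eme10}).
\begin{itemize}
\item $\Ord(\Pi)$ is an admissible unitary Banach representation of $\Q_p^\times$.
\item For a unitary character $\delta$, its $\delta$-eigenvectors are the $f\in\Pi^{N_0}$ such that, for all non-zero $a\in\Z_p$,
\[\sum_{b\in\Z_p/a^2\Z_p}\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}f=\delta(a)f.\]
\item For each such $f$ there is an equivariant map $\mathrm{Ind}_{\overline P}^{\SL_2(\Q_p)}\delta\to\Pi$. It sends to $f$ the function that is supported on $\overline PN_0$ and equals $1$ on $N_0$.
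\end{itemize}

Suppose $\delta(a)=a^j\psi(a)$ with $j\geq0$ and $\psi$ smooth. The function just mentioned is then $g_{11}^j$ times a smooth function. So $f\in V_j\otimes\cA_j$, and the local components at $v$ that it generates are constituents of $I(\psi|\cdot|)$.

Conversely, $V_j\otimes I(\chi)$ contains an eigenvector with $\delta(a)=a^j\chi(a)|a|^{-1}$. This character is unitary when $\chi(p)$ has valuation $-(j+1)$. So every ordinary eigenform occurring in $\Pi$ contributes to $\Ord(\Pi)$.
\end{para}

\begin{para}
Let $\gamma=1+p^3$ and $u=\gamma^2$. Let $X$ act on $\Ord(\Pi)$ as $\gamma^{-1}$ times the group element $\gamma\in\Q_p^\times$. The dual of $\Ord(\Pi)$, tensored with $\Qb_p$, is a finitely generated $\Lambda$-module. Let $\T$ be the $\Lambda$-algebra of its endomorphisms generated by $\Q_p^\times$ and the $t_\kl$.

A \emph{Hida family} is a quotient $\I$ of $\T$ by a minimal prime, such that $\I$ is torsion-free over $\Lambda$. We embed it in $\Omega$. A non-zero element of $\I$ vanishes at only finitely many points.

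Call a point $x$ \emph{arithmetic of index $m\geq0$} if $X(x)\in u^m\mu$. Since $\T$ acts faithfully on a finitely generated module, every point has a non-zero eigenspace in $\Ord(\Pi)\otimes\Qb_p$. By \ref{ord}, an arithmetic point comes from an eigenform $\pi_x$, with $j=2m+1$. If $X(x)=u^m\zeta$, the component of $\pi_x$ at $v$ belongs to a principal series $I(\chi)$ with $\chi(\gamma)=\zeta$.

We say that $\I$ has CM if there is a quadratic extension of $F$ such that $t_\kl=-1$ in $\I$ for all inert primes $\kl\notin\Sigma$. In that case every $\pi_x$ has CM, by strong multiplicity one.
\end{para}

\begin{thm}\label{familyCM}
Every Hida family $\I$ has CM.
\end{thm}

\begin{para}\label{good}
Until the end of the proof, suppose that $\I$ does not have CM. If $\pi_x$ has CM by a quadratic extension, this extension is unramified outside $\Sigma$ and $t_\kl(x)=-1$ at its inert primes. There are finitely many such extensions. Therefore $\pi_x\in\cP$ for all but finitely many arithmetic points $x$.
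\end{para}

\subsection{The exponents of a Hecke eigenvalue}

Extend $s\mapsto u^s$ to a homomorphism $\Q_p\to\Qb_p^\times$.

\begin{lem}\label{minpoly}
The element $t_\kl\in\I$ is algebraic over $\Qb_p(X^s:s\in\Q_p)$. Its minimal polynomial $P_\kl$ lies in $\cR[Y]$. If $X^s$ occurs in $P_\kl$, then $u^s\in\Qb$.
\end{lem}

\begin{proof}
Fix $m\geq0$. By Lemma \ref{Pprops}(2) and (3), Proposition \ref{rigid} applies with $u^{-m}X$ in place of $X$. So $t_\kl$ is integral over $\cR_m=\Qb[u^{-ms}X^s:s\in\Q_p]$. This ring is integrally closed in $\Qb_p(X^s:s\in\Q_p)$. Hence $P_\kl\in\cR_m[Y]$. Taking $m=0$ and $m=1$ gives the lemma.
\end{proof}

\begin{para}\label{rescale}
Let $\Xi_\kl\subset\Q_p$ be the group generated by the exponents $s$ that occur in $P_\kl$. Let
\[W_\kl\subset\Qb^\times\otimes\Q\]
be the $\Q$-span of the $u^s$ with $s\in\Xi_\kl$. Then $W_\kl=0$ if and only if $t_\kl$ is constant.

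When we deal with finitely many $\kl$, we may assume $\Xi_\kl\subset\Z_p$. Indeed, replace $X$ by $X^{1/p^a}$ and $\I$ by $\I[X^{1/p^a}]$. This multiplies $\Xi_\kl$ by $p^a$ and does not change $W_\kl$. Arithmetic points of index $m$ of the new ring lie over arithmetic points of index $p^am$ of the old one, so \ref{good} remains valid.

With this assumption, the value of $X^s$ at $X=u^m\zeta$ is $u^{ms}\zeta^s$.
\end{para}

\begin{lem}\label{units}
Let $\alpha\in W_\kl$. Then $|\alpha|_\kq=1$ for every finite or infinite place $\kq$ of $\Qb$ not above $\kl$. The sum of the $W_\kl$ is direct.
\end{lem}

\begin{proof}
Let $F_1\supset F$ be a number field containing the numerical coefficients of $P_\kl$ and the numbers $u^s$, $s\in\Xi_\kl$. Fix $m$. We claim that $P_\kl(X(x);Y)$ is the minimal polynomial of $t_\kl(x)$ over $F_1(\mu)$, for all but finitely many points $x$ of index $m$. Otherwise Proposition \ref{rigid} would give an equation for $t_\kl$ of degree less than $\deg P_\kl$.

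Thus, for all but finitely many $\zeta\in\mu$, every root of $P_\kl(u^m\zeta;Y)$ has the form $t_\kl(\pi)$ with $\pi\in\cP$.

Let $c(X)=\sum_sc_sX^s$ be a coefficient of $P_\kl$. By Lemma \ref{Pprops}(2), $c(\zeta)$ is real for almost all $\zeta$. So $\sum c_sX^s$ and $\sum\bar c_sX^{-s}$ agree at infinitely many points, and are therefore equal. In particular, the set of exponents of $c$ is stable under $s\mapsto-s$.

By the same lemma, $|c(u^m\zeta)|_\kq\leq C$ for every $m$ and almost all $\zeta$, where $C$ does not depend on $m$. Choose $b$ so that the exponents of $c$ are distinct modulo $p^b$. For each exponent $s$,
\[p^bc_su^{ms}\zeta^s=\sum_{\xi\in\mu_{p^b}}\xi^{-s}c(u^m\zeta\xi).\]
Taking $\zeta$ of large order, we see that $|u^{ms}|_\kq$ is bounded as $m\to\infty$. So $|u^s|_\kq\leq1$, and equality holds by symmetry.

For the last claim, recall Kronecker's theorem: an algebraic number of absolute value one at every place is a root of unity. So a non-trivial element of $W_\kl$ is a non-unit at some place above $\kl$, and at such a place the elements of all other $W_{\kl'}$ are units.
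\end{proof}

\subsection{The Galois action on the exponents}

The following is the main step.

\begin{prop}\label{proportional}
Let $\sigma\in G_F$, and let $\kl_1\neq\kl_2$ be primes with $W_{\kl_1},W_{\kl_2}\neq0$. There is $c\in\Qb_p$ such that
\[\log_p\sigma(\alpha)=c\log_p\alpha\qquad\text{for all }\alpha\in W_{\kl_1}\oplus W_{\kl_2}.\]
\end{prop}

\begin{proof}
Write $\Xi_i=\Xi_{\kl_i}\subset\Z_p$. By Lemma \ref{units}, the sum $\Xi=\Xi_1+\Xi_2$ is direct. Put $\phi(s)=\log_p\sigma(u^s)$ for $s\in\Xi$. On the torus with coordinate ring $\Qb_p[X^s:s\in\Xi]$ we have two invariant derivations,
\[D_1X^s=sX^s,\qquad D_2X^s=\phi(s)X^s.\]
We must show that $D_2$ is a multiple of $D_1$.

Let $Q_i\in\Qb[X^s:s\in\Xi_i][Y_i]$ be obtained by applying $\sigma$ to the numerical coefficients of $P_{\kl_i}$. It defines an irreducible variety $\mathcal Y_i$ over $\Qb_p$, finite over the torus of $\Xi_i$. The polynomial $D_1Q_i$ is non-zero and has smaller degree in $Y_i$ than $Q_i$. So it does not vanish identically on $\mathcal Y_i$. Consider
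\[J_0=D_1Q_1\,D_2Q_2-D_2Q_1\,D_1Q_2.\]

Suppose first that $J_0$ vanishes on $\mathcal Y_1\times\mathcal Y_2$. The rational functions $D_2Q_i/D_1Q_i$ live on different factors and are equal, so both are a constant $c'$. Then $(D_2-c'D_1)Q_i$ vanishes on $\mathcal Y_i$ and has smaller degree than $Q_i$, so it is zero. This says that $\phi(s)=c's$ for all $s\in\Xi$, as required.

Suppose now that $J_0$ does not vanish identically. We will contradict Proposition \ref{transv}. The norm $\nu=\sum_s\nu_sX^s$ of $J_0$ from $\mathcal Y_1\times\mathcal Y_2$ to the torus is non-zero.

For $m\geq0$ and $\zeta\in\mu$, choose a point $x$ of $\I$ with $X(x)=u^m\sigma^{-1}(\zeta)$. Apply $\sigma$ to the equations $P_{\kl_i}(X(x);t_{\kl_i}(x))=0$. We find that
\begin{equation}\label{gridpt}
X^s=\sigma(u^s)^m\zeta^s,\qquad Y_i=\sigma(t_{\kl_i}(x))
\end{equation}
is a point of $\mathcal Y_1\times\mathcal Y_2$.

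For fixed $m$, the power series $\sum_s\nu_s\sigma(u^s)^mX^s\in\Lambda$ is non-zero, so it has finitely many zeros. Hence, for all but finitely many $\zeta$, the function $J_0$ does not vanish at the point \eqref{gridpt}, and the $Y_i$ are eigenvalues of $\sigma\pi_x\in\cP$.

For $b$ large, after enlarging $L$, the substitution
\[X^s\mapsto(1+T_1)^s\exp(p^b\phi(s)T_2)\]
takes values in $\cO[[T_1,T_2]]^\times$. Let $f_i\in R[Y_i]$ be the image of $Q_i$. Under this substitution $D_1$ becomes $(1+T_1)\partial_1$ and $D_2$ becomes $p^{-b}\partial_2$. So the Jacobian $J$ of \ref{large} is a unit times the image of $J_0$.

The numbers $\sigma(u^s)$ are $p$-adic units by Lemma \ref{units}. So if $m$ is sufficiently divisible, then $m/p^b\in p\Z_p$ and $\exp(m\phi(s))=\sigma(u^s)^m$. For such $m$, the point $z=(\zeta-1,m/p^b)$ maps to the point of the torus in \eqref{gridpt}.

Let $M$ be the dual of the unit ball of $\Pi^{\mathrm{tot}}$, with the operators $t_{\kl_1},t_{\kl_2}$. By Lemma \ref{Pprops}(1), the point $z$ is large for every such $m$ and all but finitely many $\zeta$. This contradicts Proposition \ref{transv}.
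\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{familyCM}]
By \ref{good}, we can choose arithmetic points $x,x'$ of different indices such that $\pi=\pi_x$ and $\pi'=\pi_{x'}$ do not have CM. Their weights differ, so they are not twists of each other. By \ref{facts}(c), there are infinitely many $\kl$ with $t_\kl$ non-constant. So $W=\bigoplus_\kl W_\kl$ is infinite-dimensional.

Let $\sigma\in G_F$. The constant in Proposition \ref{proportional} is determined by either one of the two primes. Hence there is a single $c_\sigma$ with $\log_p\sigma(\alpha)=c_\sigma\log_p\alpha$ for all $\alpha\in W$.

We now use the $p$-adic six exponentials theorem \cite{Se66}. Let $a_1,a_2\in\Qb_p$ be linearly independent over $\Q$, and likewise $b_1,b_2,b_3$. The theorem says that if all six numbers $\exp(a_ib_j)$ converge, then one of them is transcendental.

Choose independent elements $\alpha_1,\alpha_2,\alpha_3\in W$. They are $p$-adic units, so their logarithms are linearly independent over $\Q$. Let $b_j$ be a sufficiently divisible multiple of $\log_p\alpha_j$, and take $(a_1,a_2)=(1,c_\sigma)$. All six exponentials are then algebraic. Therefore $c_\sigma\in\Q$, and $\sigma(\alpha)=\alpha^{c_\sigma}$ in $\Qb^\times\otimes\Q$. Conjugate numbers have the same height, so $c_\sigma=\pm1$.

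Thus $G_F$ acts on $W$ through a character $\eta:G_F\to\{\pm1\}$. Complex conjugation acts by inversion, by Lemma \ref{units}. So $\eta$ cuts out a quadratic extension $E/F$.

Let $\kl\notin\Sigma$ be inert in $E$ and let $\alpha\in W_\kl$. A power of $\alpha$ lies in $E$ and has norm one over $F$. It is therefore a unit at the unique prime of $E$ above $\kl$. By Lemma \ref{units} and Kronecker's theorem, $\alpha$ is trivial. So $t_\kl$ is constant, and $t_\kl(\pi)=t_\kl(\pi')$ for all inert $\kl\notin\Sigma$.

The adjoint lifts $\Ad\pi$ and $\Ad\pi'$ are cuspidal on $\GL_3$ by \cite{GJ78}. The isobaric representations
\[\Ad\pi\boxplus(\Ad\pi'\otimes\eta)\qquad\text{and}\qquad\Ad\pi'\boxplus(\Ad\pi\otimes\eta)\]
agree at the split primes trivially, and at almost all inert primes by what we have just proved. By the theorem of Jacquet--Shalika \cite{JS81}, they have the same cuspidal summands.

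The representations $\Ad\pi$ and $\Ad\pi\otimes\eta$ have different central characters. Hence $\Ad\pi\cong\Ad\pi'$. By \ref{facts}(c), $\pi'$ is a twist of $\pi$. This is a contradiction.
\end{proof}

\begin{para}\label{endproof}
\emph{Proof of Theorem \ref{main}.} Suppose there are infinitely many twist classes. The place in condition (4) is real or divides $\mathfrak n$, and it is not $v$, because $\pi_v$ is a principal series. So we may assume it is a fixed place $w$.

The conductors away from $v$ are bounded. Hence, for a sufficiently small $K^v$, all these forms lie in $\cP$ and occur in $\Pi$. By \ref{ord} and \ref{facts}(c), they define infinitely many points of $\T$.

The algebra $\T$ is finite over $\Lambda$. So it has finitely many irreducible components, and those that are torsion over $\Lambda$ are single points. Hence one of our forms lies on a Hida family. By Theorem \ref{familyCM} it has CM, a contradiction. \qed
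\end{para}

\begin{rem}\label{limits}
Condition (4) of Theorem \ref{main} is used only to find the quaternion algebra $B$. Ordinarity is used only to place infinitely many forms in a family that contains all weights and all wild characters.

The hypothesis $F_v=\Q_p$ is essential to the method. A torsion module saves one power of $p^n$ in the count of eigenforms, and this bounds the Hecke fields only because $K$ has dimension three. For a Bianchi family of parallel weight the relevant group has dimension six, and the proof of Lemma \ref{Pprops}(3) fails.
\end{rem}

\end{document}
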